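\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\def\E{{\bf E}\,}
\def\P{{\bf P}}
\def\Tr{{\rm Tr}\,}
\def\bS{{\mathbb S}}
\def\bR{{\mathbb R}}
\def\CL{{\cal L}}
\def\CU{{\cal U}}
\def\CK{{\cal K}}
\def\CC{{\cal C}}
\def\CY{{\cal Y}}
\def\CS{{\cal S}}
\def\vep{\varepsilon}
\def\s{\sigma}
\def\la{\langle}
\def\ra{\rangle}
\def\vs{\vskip 0.2cm}

\begin{document}
\title{On the Largest Eigenvalues of Strongly Diluted\\ Large Wigner Random Tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider random symmetric tensors of order $k\ge3$ and dimension $n$ with independent entries, of which on average $\rho$ per fiber are non-zero. For matrices, strong dilution destroys the universality of the spectral edge. We show that for every higher order universality survives down to $\rho=b\log n$, where $b$ is a constant.

The largest eigenvalues converge to a Poisson point process, the largest one has the Gumbel law, and the centering does not depend on $\rho$ or on the law of the entries. The corresponding eigenvectors are optimally delocalized. In particular, we obtain the limit law at the spectral edge of the Erd\H os--R\'enyi $k$-uniform hypergraph, in the sense of Friedman and Wigderson, whenever $np(1-p)\ge b\log n$. The order $\log n$ cannot be lowered.
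\end{abstract}

{\it Running title:} Strongly Diluted Wigner Random Tensors

\section{Introduction, main results and discussion}

The largest eigenvalue of a Wigner matrix has the same limit law as that of a Gaussian matrix \cite{Sos}. One can ask how much of this universality is left when the matrix is diluted, so that a row has on average only $\rho\ll n$ non-zero entries. Khorunzhiy \cite{Kh} computed the moments of order proportional to $\rho$ for $\rho=o(n^{1/5})$ and found that they depend on the fourth moment $V_4$ of the entries through the ratio $V_4/\rho$. He concluded that strong dilution changes the spectral edge, and he singled out $\rho=O(\log n)$ as the regime of particular interest.

Later work has confirmed this conclusion for matrices. The edge is shifted by about $V_4/\rho$ \cite{LS}. For $n^\vep\le\rho\le n^{1/3-\vep}$ its fluctuations are Gaussian \cite{HLY,HK}, and the Tracy--Widom law reappears only after a random correction is subtracted \cite{HY}. When $\rho$ is below a constant multiple of $\log n$, vertices of large degree create outliers \cite{ADK,TY}.

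In the present paper we study the same question for tensors of a fixed order $k\ge3$. Let $e$ run over the $k$-element subsets of $\{1,\dots,n\}$, write $x_e=\prod_{i\in e}x_i$, and consider the polynomial
$$
h(x)=\sqrt{k!/n}\ \sum_e\xi_e\,x_e ,\qquad x\in\bR^n. \eqno(1.1)
$$
The {\it eigenvectors} and {\it eigenvalues} of the tensor are the critical points and critical values of $h$ on the unit sphere $\bS$. For even $k$ we always count $x$ and $-x$ as one point. We say that the array $\xi$ is {\it $b$-admissible} if its entries are independent and
$$
\E\xi_e=0,\qquad \E\xi_e^2=1,\qquad |\xi_e|\le B:=\sqrt{n/(b\log n)}. \eqno(1.2)
$$
The laws may depend on $e$ and $n$, and they need not be symmetric. The dilute Wigner ensemble is the case where $\xi_e=a_e\sqrt{n/\rho}$ with probability $\rho/n$ and $\xi_e=0$ otherwise, the weights $a_e$ being centered, of variance one and bounded by $U$. It is admissible when $\rho\ge bU^2\log n$.

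The norm of a sparse random tensor was introduced by Friedman and Wigderson \cite{FW} as the second eigenvalue of a random hypergraph. Their bounds, and those of \cite{ZZ1}, contain logarithmic losses. Removing such losses is the subject of the recent papers \cite{LP,ZZ2,DW}, which estimate the norm up to constant factors.

Much more is known for the isotropic Gaussian tensor, that is, for the spherical $k$-spin model. Auffinger, Ben Arous and \v Cern\'y \cite{ABC} found the limit of the largest eigenvalue. Subag and Zeitouni \cite{SZ}, using \cite{Sub}, proved that its fluctuations have order $1/n$ and obey the Gumbel law. For dense non-Gaussian tensors, Sawhney and Sellke \cite{SS} proved that the limit is universal, with an error $n^{-c}$; see \cite{CLS} for the mean number of critical points. We do not know of a published result on the fluctuations in a non-Gaussian case.

Let $\mu$ be the semicircle law of variance $k(k-1)$. Let $E_0$ be the unique zero of the function
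$$
\Theta(s)=\frac{1-\log k}2-\frac{s^2}2+\int\log|ks-t|\,\mu(dt)
$$
with $kE_0>2\sqrt{k(k-1)}$. We set
$$
\chi=\int\frac{\mu(dt)}{kE_0-t},\qquad c_0=-\Theta'(E_0)=E_0-k\chi,\qquad m_n=E_0n-\frac{\log n}{2c_0}+K_0,
$$
where $K_0=K_0(k)$ is the explicit constant of \cite[Section 2]{SZ}. Finally, let
$$
\ell=\binom k2,\qquad \kappa=\ell\Big(\frac32E_0-\chi\Big).
$$
For $k=3$ we have $E_0\approx1.657$, $\chi\approx0.344$ and $c_0\approx0.625$.

\vs
{\bf Theorem 1.1.} {\it For every $k\ge3$ there are constants $b_0$ and $C$ such that the following holds for every sequence of $b_0$-admissible arrays, as $n\to\infty$.

(a) The points $nh(x)-m_n+\kappa$, where $x$ runs over the eigenvectors, converge in law in the vague topology to the Poisson process of intensity $e^{-c_0t}dt$.

(b) For every real $t$,
$$
\P\Big(n\max_{\bS}h-m_n+\kappa\le t\Big)\to\exp\{-e^{-c_0t}/c_0\}. \eqno(1.3)
$$

(c) With probability tending to one, every eigenvector $x$ with $nh(x)\ge m_n-\log n$ satisfies $\max_i|x_i|\le C\sqrt{\log n/n}$.}

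\vs
Let ${\cal A}$ be the symmetric adjacency tensor of the random $k$-uniform hypergraph in which each edge is present independently with probability $p$. With $\xi_e=({\cal A}_e-p)/\sqrt{p(1-p)}$ we have $\la{\cal A}-\E{\cal A},x^{\otimes k}\ra=\sqrt{k!\,np(1-p)}\,h(x)$. This gives the following statement.

\vs
{\bf Corollary 1.2.} {\it If $np(1-p)\ge b_0\log n$, then
$$
\max_{x\in\bS}\,\la{\cal A}-\E{\cal A},x^{\otimes k}\ra=\sqrt{k!\,np(1-p)}\,\Big(E_0-\frac{\log n}{2c_0n}+\frac{K_0-\kappa+\Xi_n}{n}\Big),
$$
where $\Xi_n$ converges in law to the Gumbel distribution (1.3).}

\vs
{\bf Proposition 1.3.} {\it There is $b'=b'(k)>0$ such that, for the random hypergraph with $np\to\infty$ and $np\le b'\log n$, we have $\max_\bS|h|\ge E_0+1$ with probability tending to one.}

\vs
{\it Remarks}

1. By Banach's theorem \cite{Ban}, $\max_\bS|h|$ equals the norm of the associated multilinear form. For odd $k$ this norm is $\max_\bS h$, so Corollary 1.2 gives the limit law of the second eigenvalue $\|{\cal A}-\E{\cal A}\|$. For even $k$ the theorem applies to $h$ and to $-h$ separately and determines the norm up to a tight multiple of $1/n$. We do not find the joint law of the two edges.

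2. Proposition 1.3 shows that the hypothesis is optimal up to the value of $b_0$. We do not find the best value.

3. The shift $\kappa$ is caused only by the absence of entries with repeated indices, and it is the same for Gaussian $\xi_e$.

\vs
Let us compare this result with the matrix case. The fourth moments contribute to $n\max h$ a term of order $V_4\,n^{3-k}/\rho$. For $k=2$ this corresponds to the correction found in \cite{Kh}. For $k\ge3$ it vanishes as soon as $\rho\to\infty$. However, when $k=3$ and $\rho$ is of order $\log n$, it is only of order $1/\log n$. A proof of universality therefore cannot lose any power of the logarithm.

The proof has three parts. In Section 3 we show that a vector with macroscopic mass on few coordinates is not nearly optimal. Separating large from flat coordinates goes back to Kahn and Szemer\'edi \cite{FKS}, and the use of Lindeberg's method on the flat part follows \cite{SS}. The new ingredient is Lemma 3.2. It exposes the large coordinates one at a time and bounds their contribution by a piece of the Parisi functional, with the sharp constant.

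Next we add a convex penalty that forces delocalization and compare the local maxima for two arrays, up to an error $O(1/\log n)$. Third moments are removed by a sign symmetry, which plays the role of the unmatched indices of random matrix theory (see e.g.\ \cite{HK}). Finally, a cavity argument shows that the penalty is not active. It rests on the strict inequality $c_0k\chi<1$.

\section{Forms, critical points and the Gaussian ensemble}

A {\it form} is a homogeneous polynomial of degree $k$ on $\bR^n$, and $\|h\|=\max_\bS|h|$. On the ball of radius 2 all derivatives of $h$ are bounded by $C\|h\|$. For $x\in\bS$ and $v\perp x$ we set
$$
Q_x(v)=kh(x)|v|^2-\nabla^2h(x)[v,v].
$$
This is minus the Riemannian Hessian of $h$. We also use the variables $\s=\sqrt n\,x$ and $H(\s)=nh(x)$.

We write $x_S$ for the vector equal to $x$ on $S$ and to zero elsewhere. We put $\CL(s)=s\log(en/s)$ and $\CL(0)=0$, so that $\binom ns\le e^{\CL(s)}$. We fix $D=100k$, and {\it with high probability} means with probability $1-O(n^{-D})$, uniformly over admissible arrays. The letters $C,c$ denote positive constants that depend only on $k$, unless stated otherwise. We always take $b\ge1$ and $n$ large.

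The standard formulas for the semicircle law give
$$
kE_0=1/\chi+k(k-1)\chi,\quad k(k-1)\chi^2<1,\quad \int\log(kE_0-t)\,\mu(dt)=\tfrac12k(k-1)\chi^2-\log\chi .
$$
Together with $\Theta(E_0)=0$, they imply
$$
c_0>0,\qquad \chi+c_0=\frac1{k\chi},\qquad c_0E_0=\log\frac1{k\chi^2}. \eqno(2.1)
$$
Let $\nu(t)=t^k$ and $\phi_*(t)=\chi+c_0(1-t)$. For a positive function $\phi$ put
$$
I_\phi(q,q')=\frac12\int_q^{q'}\Big(\nu''(t)\phi(t)+\frac1{\phi(t)}\Big)dt .
$$
By (2.1),
$$
I_{\phi_*}(0,1)=\frac12\Big(k\chi+c_0+\frac1{c_0}\log\frac{\chi+c_0}\chi\Big)=E_0. \eqno(2.2)
$$
We also set $\gamma=\frac12\big(kE_0-2\sqrt{k(k-1)}\big)>0$.

The isotropic Gaussian form $h^G$ is centered and has covariance $\la x,y\ra^k/n$. It is a sum $h^G=h^o+h^d$ of independent forms. Here $h^o$ is (1.1) with standard Gaussian $\xi_e$, and $h^d$ contains the monomials with a repeated index. Truncating the entries at $n^{1/4}$ and renormalizing changes $h^o$ by less than $e^{-n^{1/3}}$, outside an event of probability $e^{-n^{1/3}}$. We therefore treat $h^o$ as admissible.

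We use two known results.

\vs
{\bf (G1)} (\cite{SZ}, Section 1, and \cite{Sub}.) The critical values of $H^G$, shifted by $-m_n$, converge to the Poisson process of intensity $e^{-c_0t}dt$. Their intensity converges locally uniformly, and $\max H^G-m_n$ is tight. For fixed $L$, the critical points with values above $m_n-L$ are local maxima with probability tending to one. The largest overlap $|\la x,x'\ra|$ between two of them with $x\ne\pm x'$ tends to zero in probability.

\vs
{\bf (G2)} (\cite{CS}, Theorem 1.) Let $Y$ be a centered Gaussian field on $\bS$ with covariance $\tilde\nu(\la x,x'\ra)/n$, where $\tilde\nu$ is a polynomial with non-negative coefficients and no terms of degree below 2. For a vector $y$ of fixed length and every positive non-increasing affine function $\phi$ on $[0,1]$,
$$
\limsup_{n\to\infty}\E\max_{x\in\bS}\big(Y(x)+\la y,x\ra\big)\le\frac12\phi(0)|y|^2+\frac12\int_0^1\Big(\tilde\nu''\phi+\frac1\phi\Big).
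$$
The expectation is Lipschitz, uniformly in $n$, in $|y|$ and in the square roots of the coefficients of $\tilde\nu$. Hence the bound is uniform over compact sets of these parameters.

\vs
By (G2), (2.2) and Gaussian concentration, $\P(\|h^G\|>E_0+\eta)$ is exponentially small for every $\eta>0$. The next two lemmas are proved in Section 5.

\vs
{\bf Lemma 2.1.} {\it For every $0<\vep<\gamma$ there is $\delta>0$ with the following property. Let $u\in\bS$ be deterministic, and let $\pi$ be a deterministic 1-Lipschitz function on $\bS$ with mean at most $\vep/4$. With probability at least $1-e^{-\delta n}$, every $x\in\bS$ with $h^G(x)\ge E_0-\delta$ satisfies
$$
\pi(x)\le\vep,\qquad|\nabla^2h^G(x)[u,u]|\le\vep,\qquad|n^{-1}\Tr Q_x^{-1}-\chi|\le\vep,
$$
$$
Q_x(v)\ge\max\{2\gamma,\la u,v\ra^2/\chi\}-\vep\quad\hbox{for all unit }v\perp x.
$$}

{\bf Lemma 2.2.} {\it For $\beta>c_0$, the sum of $e^{\beta(H^G(\s)-m_n)}$ over all local maxima $\s$ of $H^G$ is tight.}

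\vs
Finally, let $X$ be a sum of independent centered variables, each bounded by $a$ in absolute value. We will use Bennett's inequality in the form
$$
\log\E e^{tX}\le\tfrac12t^2e^{|t|a}\,\E X^2. \eqno(2.3)
$$
We write $\omega=\sqrt{k!/(b\log n)}$ for the bound on the coefficients of (1.1).

\section{Vectors of localized type}

The main result of this section is the following.

\vs
{\bf Theorem 3.1.} {\it For every $\vep>0$ there are $\delta>0$ and $b$ such that, for $b$-admissible arrays, the following holds with high probability. We have $\|h\|\le E_0+\vep$, and every $x\in\bS$ with $h(x)\ge E_0-\delta$ satisfies
$$
|x_S|\le4\sqrt{\CL(|S|)/n}+\vep\quad\hbox{for all }S, \eqno(3.1)
$$
$$
Q_x(v)\ge\max\{2\gamma,|v_S|^2/\chi\}-\vep\quad\hbox{for all unit }v\perp x\hbox{ and all }|S|\le\delta n. \eqno(3.2)
$$}

\subsection{Exposure of the large coordinates}

For an integer $L\ge3$, let $\CU_L$ be the set of $u\in n^{-1/2}{\mathbb Z}^n$ such that $|u|\le1$ and all non-zero coordinates have modulus at least $L/\sqrt n$. For large $L$,
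$$
|\CU_L|\le e^{n/L}\Big(1+2\sum_{j\ge L}e^{-j^2/L}\Big)^n\le e^{2n/L}. \eqno(3.3)
$$
For $\theta,\alpha>0$ consider the function
$$
\psi_{\theta,\alpha}(y)=\max_{|z|\le\theta}\Big(zy-\frac{z^2}{2\alpha}\Big).
$$
It is non-negative, and non-decreasing in $\theta$ and $\alpha$. Its derivative is bounded by $\theta$ and is $\alpha$-Lipschitz. Moreover,
$$
\psi(y)=\frac{\psi'(y)^2}{2\alpha}+\theta\,\Big|y-\frac{\psi'(y)}\alpha\Big|. \eqno(3.4)
$$

{\bf Lemma 3.2.} {\it Let $\phi$ be a positive non-increasing function on $[0,1]$, and let $0<\vep<1$. If $b$ and $L$ are large enough, the following holds with high probability. For every $u\in\CU_L$, with support $S$ and $q=|u|^2$, the sum
$$
\Psi(u)=\sum_{l\notin S}\psi_{L/\sqrt n,\,\phi(q)}(\partial_lh(u))
$$
satisfies
$$
\Psi(u)\le C_1:=I_\phi(0,1)+2,\qquad h(u)+\Psi(u)\le I_\phi(0,q)+2\vep. \eqno(3.5)
$$}

{\it Proof.} Order the support $i_1,\dots,i_s$ of $u$ by decreasing modulus, breaking ties by the index. Write $\theta_r=|u_{i_r}|=j_r/\sqrt n$, $S_r=\{i_1,\dots,i_r\}$, $u^r=u_{S_r}$ and $q_r=|u^r|^2$. Let $\alpha_r$ be the mean of $\phi$ over $[q_{r-1},q_r]$. The functions $\psi_r=\psi_{\theta_r,\alpha_r}$ are non-increasing in $r$. Put $g_r(l)=\partial_lh(u^r)$ and
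$$
\Psi_r=\sum_{l\notin S_r}\psi_r(g_r(l)),\qquad\Delta_r=\sum_{l\notin S_r}\big[\psi_r(g_r(l))-\psi_r(g_{r-1}(l))\big],
$$
with $\Psi_0=0$. Then $\Psi(u)\le\Psi_s$ and $\Psi_r+\psi_r(g_{r-1}(i_r))\le\Psi_{r-1}+\Delta_r$.

Since $h$ is affine in each coordinate, $h(u)=\sum_ru_{i_r}g_{r-1}(i_r)$. The $r$-th term is at most $\psi_r(g_{r-1}(i_r))+\theta_r^2/(2\alpha_r)$. Summing over $r$ and using Jensen's inequality, we get
$$
\Psi_s\le\sum_r\Delta_r,\qquad h(u)+\Psi_s\le\sum_r\Delta_r+\frac12\int_0^q\frac{dt}{\phi(t)}. \eqno(3.6)
$$

{\it One step.} Fix $u$. We have $g_r(l)-g_{r-1}(l)=u_{i_r}X_l$, where
$$
X_l=\sqrt{k!/n}\sum_{f\subset S_{r-1},\,|f|=k-2}\xi_{f\cup\{i_r,l\}}\,u_f,\qquad l\notin S_r .
$$
No entry occurs for two different pairs $(r,l)$. So the $X_l$ are independent of each other and of the previous steps. Their terms are bounded by $\omega$, and $\E X_l^2\le\nu''(q_{r-1})/n$. With $z_l=\psi_r'(g_{r-1}(l))$ we have $\Delta_r\le\Delta'+\Delta''$, where
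$$
\Delta'=u_{i_r}\sum_lz_lX_l,\qquad\Delta''=\theta_r^2\sum_l\min\{\alpha_rX_l^2/2,\ 2|X_l|\}.
$$
Set
$$
K=\frac{2D+9}\vep,\quad\Lambda=K\log j_r,\quad\lambda_r=\frac\Lambda{\theta_r^2},\quad\bar\Delta_r=\theta_r^2\Big(\frac12\alpha_r\nu''(q_{r-1})+\vep\Big).
$$
We condition on the previous steps and suppose that $\Psi_{r-1}\le C_1$. By (3.4), $|z|^2\le2\phi(0)C_1$. Since $|z_l|\le\theta_r$ and $2K\omega\le1$ for large $n$, (2.3) gives
$$
\log\E e^{2\lambda_r\Delta'}\le2k^2\Lambda^2|z|^2j_r^{-2}e^{2\Lambda\omega}\le4k^2\phi(0)C_1K^2\,\frac{\log^2j_r}{j_r}\le1,
$$
provided $L$ is large.

To treat $\Delta''$, choose $\eta>0$ with $(e^\eta-1)k^2\phi(0)\le2\vep$, and define $t_0$ by $K\phi(0)t_0^2\log n=\eta$. Let $Y_l=2\Lambda\min\{\alpha_rX_l^2/2,2|X_l|\}$. If $|X_l|\le t_0$, then $e^{Y_l}-1\le e^\eta\Lambda\alpha_rX_l^2$.

For the larger values take $T=\log n/(2\omega)$. Then $Y_l\le T|X_l|/2$ for large $n$, and (2.3) gives $\log\E e^{\pm TX_l}\le k^2T^2/\sqrt n\le1$. Hence
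$$
\E\big[e^{Y_l};\,|X_l|>t_0\big]\le6e^{-Tt_0/2}\le6n^{-3}
$$
if $b$ is large. This is where a lower bound on $b$ is needed. Summing over $l$, we get $\log\E e^{2\lambda_r\Delta''}\le2\lambda_r\bar\Delta_r+1$.

Let $\tilde\Delta_r=(\Delta_r-\bar\Delta_r)\,{\rm I}\{\Psi_{r-1}\le C_1\}$. By the Cauchy--Schwarz inequality, the conditional expectation of $e^{\lambda_r\tilde\Delta_r}$ is at most $e$. Therefore $N(u)=\sum_{r\le s}\lambda_r\tilde\Delta_r$ satisfies $\E e^{N(u)}\le e^s$.

\vs
{\it Union bound.} Put
$$
{\cal E}(u)=5\sum_{r\le s}\log j_r+2nj_s^{-3}+(D+1)\log n .
$$
The sum of $e^s\prod_rj_r^{-5}$ over all $u$ with $j_s=j$ is at most $(1+2\sum_{i\ge j}i^{-4})^n\le e^{2n/j^3}$. There are at most $\sqrt n$ values of $j$. So with probability at least $1-n^{-D}$ we have $N(u)\le{\cal E}(u)$ for all non-zero $u\in\CU_L$.

On this event the inequality holds for every $u^r$, because $u^r\in\CU_L$. The numbers $1/\lambda_r=j_r^2/(Kn\log j_r)$ are non-increasing in $r$. Summation by parts, with ${\cal E}(u^0)=0$, gives
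$$
\sum_r\tilde\Delta_r\le\sum_r\frac{{\cal E}(u^r)-{\cal E}(u^{r-1})}{\lambda_r}\le\frac5K+\frac6{KL}+\frac{2(D+1)}K\le\vep .
$$
For the middle term we used $j_r^2(j_r^{-3}-j_{r-1}^{-3})\le3(j_r^{-1}-j_{r-1}^{-1})$, with $j_0=\infty$. For the last one we used $j_1\le\sqrt n$.

We also have $\sum_r\bar\Delta_r\le\frac12\int_0^q\nu''\phi+\vep$. By induction on $s$ and the first inequality of (3.6), $\Psi_s\le C_1$ for all $u$, so all the indicators equal one. Then $\sum_r\Delta_r\le\frac12\int_0^q\nu''\phi+2\vep$, and (3.5) follows from (3.6). $\Box$

\subsection{Flat vectors}

{\bf Lemma 3.3.} {\it Let $X_\tau=d_\tau+\sum_e\xi_ec_e(\tau)$, where the coefficients are deterministic and $\tau$ runs over a set of cardinality at most $e^{C_2n}$. Put $\bar c_e=\max_\tau|c_e(\tau)|$ and assume that
$$
\sum_ec_e(\tau)^2\le s/n,\qquad\bar c_e\le C_2n^{-3/2},\qquad\sum_e\bar c_e^2\le C_2/n .
$$
Let $X^o$ be the same family with standard Gaussian entries. Then for $n\ge n_0(C_2,s,\vep)$,
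$$
\P\big(\max X\ge\E\max X^o+\vep\big)\le e^{-n\vep^2/(4s)}.
$$}

{\it Proof.} Let $\lambda=\vep/s$ and $G=(\sum_\tau e^{n\beta X_\tau})^{\lambda/\beta}$, where $\beta=8C_2/\vep$. For $j\le3$ we have $|\partial_e^jG|\le C(n\bar c_e)^jG$, with constants depending on $\lambda$ and $\beta$. Moreover $n\bar c_eB=o(1)$ and $\E|\xi_e|^3\le B$. By Taylor's formula at $\xi_e=0$, replacing one entry by a Gaussian multiplies $\E G$ by $1+O(Bn^3\bar c_e^3)$. The product of these factors is $\exp\{O(n/\sqrt{\log n})\}$.

Gaussian concentration now gives
$$
n^{-1}\log\E e^{n\lambda\max X}\le\lambda\E\max X^o+\lambda^2s/2+\lambda C_2/\beta+o(1).
$$
The lemma follows from Markov's inequality. $\Box$

\vs
In the applications, $X^o$ is an affine functional of $h^o$. By Jensen's inequality, its expected maximum can only increase when $h^o$ is replaced by $h^G$.

\vs
{\bf Lemma 3.4.} {\it For every $\eta>0$ there are $\delta'>0$ and $b$ such that, with high probability, $\|h\|\le E_0+\eta$, and $|x_S|\le\eta$ whenever $x\in\bS$, $h(x)\ge E_0-\delta'$ and $|S|\le\delta'n$.}

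\vs
{\it Proof.} Choose $q_0>0$ with $\nu''(q_0)\phi_*(0)^2\le1/4$. Let $\phi=2\phi_*$ on $[0,q_0]$ and $\phi=\phi_*$ elsewhere. On $[0,q_0]$ this lowers the integrand of $I$ by at least a positive constant. So (2.2) gives
$$
I_\phi(0,q)+I_{\phi_*}(q,1)\le E_0-c_1q,\qquad c_1=c_1(k)>0. \eqno(3.7)
$$

Fix $\vep>0$ and a large $L$. Take $u\in\CU_L$, with support $S$ and $q=|u|^2$. Let ${\cal W}_u$ be an $L^{-1/2}$-net, of cardinality at most $(3\sqrt L)^n$, in the set of vectors $w$ that vanish on $S$ and satisfy $|w|^2=1-q$ and $\|w\|_\infty\le L/\sqrt n$. For such $w$,
$$
h(u+w)=h(u)+\la y,w\ra+Y_u(w),\qquad y=(\partial_lh(u))_{l\notin S},
$$
where $Y_u$ collects the entries with $|e\setminus S|\ge2$. Condition on all the other entries.

Let $\psi=\psi_{L/\sqrt n,\phi(q)}$ and $y'_l=\psi'(y_l)/\phi(q)$. By (3.4),
$$
\la y,w\ra\le\la y',w\ra+\Psi(u)-\tfrac12\phi(q)|y'|^2. \eqno(3.8)
$$
In view of Lemma 3.2, we only need to consider the case $|y'|^2\le2C_1/\phi(1)$.

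We apply Lemma 3.3 to $\la y',w\ra+Y_u(w)$, $w\in{\cal W}_u$, with $s=1$. Its hypotheses hold with $C_2=C_2(L)$. Indeed, $\bar c_e\le\sqrt{k!/n}\,\bar x_e$, where $\bar x_i=|u_i|$ on $S$ and $\bar x_i=L/\sqrt n$ elsewhere, and each monomial has at least two factors outside $S$.

For $h^G$, the field $Y_u$ has covariance $[\nu(q+t)-\nu(q)-\nu'(q)t]/n$, where $t=\la w,w'\ra$. Extend it, with the same covariance, to the whole sphere of radius $\sqrt{1-q}$. After rescaling, (G2) with the function $\phi_*(q+(1-q)t)/(1-q)$ bounds the expected maximum by
$$
\tfrac12\phi_*(q)|y'|^2+I_{\phi_*}(q,1)+o(1).
$$
By (3.3), the union bound over $u$ is possible when $L$ is large. Combining this with (3.5), (3.7), (3.8) and $\phi_*\le\phi$, we obtain with high probability
$$
h(u+w)\le E_0-c_1|u|^2+4\vep\quad\hbox{for all }u\in\CU_L,\ w\in{\cal W}_u. \eqno(3.9)
$$
The same bound holds for $-h$.

The points $u+w$ form a $3L^{-1/2}$-net of $\bS$. Indeed, given $x\in\bS$, let $x'$ be its part on the coordinates of modulus at least $L/\sqrt n$. Round $x'$ towards zero to get $u\in\CU_L$. Then $|u-x'|\le1/L$, and the squared norm drops by at most $2/L$. Restore the norm by increasing the moduli of the other coordinates, keeping them at most $L/\sqrt n$. This moves the vector by at most $\sqrt{2/L}$.

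It follows first that $\|h\|\le C$, and then that
$$
|h(x)|\le E_0-c_1|x'|^2+4\vep+CL^{-1/2}\quad\hbox{for all }x\in\bS .
$$
Since $|x_S|^2\le|x'|^2+L^2|S|/n$, it remains to choose $\vep$, $L$ and $\delta'$, in this order. $\Box$

\subsection{Proof of Theorem 3.1}

The norm bound is part of Lemma 3.4. It suffices to prove (3.1) and (3.2) with $C\vep$ in place of $\vep$. Let $\delta''$ be given by Lemma 2.1 for this $\vep$. Put $\eta_0=c\delta''$ and $\eta=c\vep\eta_0$ with $c$ small, and let $\delta'$ be given by Lemma 3.4 for this $\eta$. Take $L$ large, with $3/L^2\le\delta'$, and put $\delta=\min\{L^{-2},\eta\}$.

Let $x,v,S$ be as in (3.2). Let $T$ consist of $S$ and of all $i$ such that $|x_i|$ or $|v_i|$ is at least $L/\sqrt n$. Then $|T|\le3n/L^2$, so $|x_T|\le\eta$ by Lemma 3.4. Hence $(x,v)$ is within distance $C\eta$ of a pair $(y,u+w)$ of the following kind. The vector $u$ belongs to an $\eta$-net of the unit ball of $\bR^T$. The pair $(y,w)$ belongs to an $\eta$-net of the pairs that vanish on $T$ and satisfy
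$$
|y|=1,\qquad|w|\le1,\qquad\|y\|_\infty,\ \|w\|_\infty\le2L/\sqrt n .
$$
We keep only the pairs for which $|\la y,w\ra|$ and $\big||u+w|-1\big|$ are at most $C\eta$.

Fix $T$ and $u$. The function $\pi(y)=\nabla^2h(y_{T^c})[u,u]$ depends only on the entries with $|e\cap T|=2$, and we condition on these. It is a multilinear polynomial of degree $k-2\ge1$, so its mean over $\bS$ is zero. We may assume that it is $C$-Lipschitz, since this holds when $\|h\|\le E_0+1$. Consider
$$
\Gamma=\pi(y)+2\nabla^2h(y)[u,w]+\nabla^2h(y)[w,w]-kE_0+\max\{2\gamma,|u|^2/\chi\},
$$
$$
X_{y,w}=h(y)-E_0+\eta_0\Gamma .
$$
Each remaining entry enters $X$ with at least $k-1\ge2$ flat factors. So Lemma 3.3 applies, with a constant $s$ that depends only on $k$.

Replace $h$ by $h^G$ in $X$, keeping $\pi$ fixed. Then, with probability tending to one, $|\Gamma|\le C$ and $h^G\le E_0+o(1)$. By Lemma 2.1, also $\Gamma\le C\vep$ for all pairs with $h^G(y)\ge E_0-\delta''$. For the other pairs $X<0$, by the choice of $\eta_0$. By Gaussian concentration, the expected maximum is therefore at most $C\vep\eta_0$.

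Lemma 3.3 gives $\max X\le C\vep\eta_0$ for $h$, with probability at least $1-e^{-c\vep^2\eta_0^2n}$. The number of pairs $(T,u)$ is at most $\exp\{CnL^{-2}\log(L/\eta)\}$, so the union bound works for large $L$. At the pair that approximates $(x,v)$ we have $h(y)\ge E_0-C\eta$, and hence $\Gamma\le C\vep$. This gives (3.2).

To prove (3.1), repeat the argument with
$$
\Gamma=\pi(y)=\max_S\Big(|y_S|-4\sqrt{\CL(|S|)/n}\Big).
$$
This function is 1-Lipschitz and takes values in $[0,1]$. Its mean is $o(1)$. Indeed, for uniform $y$ we have $\P(|y_S|>\sqrt{|S|/n}+t)\le e^{-nt^2/3}$, and so $\P(\pi>0)\le\sum_{j\ge1}e^{-2\CL(j)}=o(1)$. $\Box$

\section{Delocalized maxima}

From now on we multiply (1.1) by $(1+3\ell/n)^{1/2}$ and keep the letter $h$ for the result. Theorem 3.1 is not affected. We undo this scaling in Section 4.4.

The constants are chosen in the following order. By (2.1), we can fix $\beta_0$ with $c_0<\beta_0<1/(k\chi)$. Let $\vep_1\le\gamma/4$ be a small constant, specified in Section 4.3. Let $\delta_1$ be such that Lemma 2.1 and Theorem 3.1 hold with $\vep_1$ and $\delta_1$. Let $A_1\ge\max\{64,\vep_1^{-2}\}$ be large. Choose $A$ so that $A-1$ exceeds the $D$-th moment of a standard Gaussian and
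$$
\frac1n\sum_{j=1}^n\big(2A_1\log(en/j)\big)^{D/2}\le A-1\quad\hbox{for all }n. \eqno(4.1)
$$
Then we choose small constants $r$, $\delta$ and $\vep_2$, each sufficiently small in terms of the preceding ones. Finally, $b=b_0$ is such that Theorem 3.1 holds for both $\vep_1$ and $\vep_2$. In Sections 4.1, 4.2, 5.2 and 5.3, the constants $C$ may depend on these parameters and on the weight $f$ defined below.

\subsection{Wells}

We introduce the convex penalty $W$ and the penalized function $\tilde H$ by
$$
P(\s)=\frac1n\sum_i\s_i^D,\qquad W(\s)=n\,(P(\s)-A)_+^D,\qquad\tilde H=H-W .
$$
We say that a form $h$ is {\it regular} if $\|h\|\le E_0+\delta$ and $Q_x\ge\gamma$ at all $x\in\bS$ with $P(\s)\le A+1$ and $h(x)\ge E_0-\delta_1/2$. By Theorem 3.1, an admissible form is regular with high probability. Let $\Omega$ be the set of forms at distance less than $\delta$ from a regular form, in the norm $\|\cdot\|$.

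Let $h\in\Omega$ and $\CK=\{\s\in\sqrt n\,\bS:\tilde H(\s)\ge n(E_0-\delta)\}$. On $\CK$ we have $P\le A+(3\delta)^{1/D}$. Consider a geodesic of length at most $r\sqrt n$ that joins two points of $\CK$. Since $P$ is convex and homogeneous, along this geodesic
$$
P\le\big(A+(3\delta)^{1/D}\big)(1+r^2)^D,\qquad h\ge E_0-\delta-Cr .
$$
For small $r$ and $\delta$ it follows that $n^{-1}\la\s,\nabla W\ra=D^2P(P-A)_+^{D-1}\le\gamma/4$, and that $Q_x\ge3\gamma/4$. So the Riemannian Hessian satisfies, along the geodesic,
$$
-{\rm Hess}\,\tilde H[y,y]\ge\frac\gamma2|y|^2+\nabla^2W[y,y]. \eqno(4.2)
$$
At the midpoint $\tilde H\le n(E_0+2\delta)$. By (4.2), the length of the geodesic is therefore at most $\sqrt{48\delta n/\gamma}\le r\sqrt n/2$.

Thus $\CK$ splits into geodesically convex sets of diameter at most $r\sqrt n/2$, at mutual distances greater than $r\sqrt n$. We call them {\it wells}. There are at most $(C/r)^n$ wells. The well $a$ contains exactly one critical point $\s^a$ of $\tilde H$, which is its point of maximum. We put $V_a=\tilde H(\s^a)$. We have
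$$
P(\s^a)\le A+1,\qquad\|\s^a\|_\infty\le Cn^{1/D}. \eqno(4.3)
$$
When $\|h\|\le E_0+\delta$ and $Q_x\ge\gamma$ at all points with $h(x)\ge E_0-\delta_1$, the same construction works with $W=0$. We then speak of the {\it wells of $H$}.

Write $H=\sum_\iota J_\iota\s_\iota$, where $\iota$ runs over the multisets of size $k$. Put $s_\iota(\s)=\prod_{i\in\iota}(1+|\s_i|)$. The next lemma is proved in Section 5.2.

\vs
{\bf Lemma 4.1.} {\it Let $h\in\Omega$ and $V_a>n(E_0-\delta)$. Then $\s^a$ and $V_a$ are locally $C^9$ functions of the coefficients $J$. For $1\le j\le9$,
$$
|\partial_\iota\s^a|\le Cs_\iota(\s^a),\qquad|\partial_{\iota_1}\cdots\partial_{\iota_j}V_a|\le Cs_{\iota_1}(\s^a)\cdots s_{\iota_j}(\s^a).
$$}

\subsection{Comparison of two arrays}

Fix $K_1$ such that $e^{-K_1n}$ times the number of wells is at most $e^{-n}$. A {\it weight} is a smooth function $f=f_n\ge0$ that vanishes on $(-\infty,-3\delta n/4]$ and satisfies
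$$
|f^{(j)}|\le C(f+e^{-K_1n}),\qquad j\le9 .
$$
Let $\vartheta$ be smooth and non-decreasing, equal to $0$ on $(-\infty,\delta/4]$ and to $K_1$ on $[\delta/2,\infty)$. For $\beta>0$ the function
$$
f_\beta(t)=e^{\beta t}\big(e^{-n\vartheta(-t/n)}-e^{-K_1n}\big)
$$
is a weight. So is $f_0+\vep f_\beta$ for $\vep>0$ and non-negative $f_0\in C_c^\infty(\bR)$, and so are its bounded translates.

For $h\in\Omega$ put
$$
Z_f=\sum_af(V_a-m_n),\qquad z_a=f(V_a-m_n)+e^{-K_1n},\qquad\CS_e=\frac{\sum_az_as_e(\s^a)^4}{1+Z_f}.
$$
By Lemma 4.1, (4.3) and H\"older's inequality, the derivatives with respect to $J$ satisfy
$$
|\partial^\alpha e^{-Z_f}|\le Cn^{|\alpha|/100}\quad(|\alpha|\le9),\qquad|\partial_e^4e^{-Z_f}|\le C\CS_e,\qquad\sum_e\CS_e\le Cn^k. \eqno(4.4)
$$
The last bound uses $\sum_es_e^4\le(\sum_i(1+|\s_i|)^4)^k$. It holds with no loss of a logarithm, and this is the purpose of the penalty.

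To obtain a globally defined function, take the indicator of the $\delta/2$-neighborhood of the regular forms. Convolve it with an even smooth product kernel of width $n^{-k}$ in each coefficient $J_\iota$. The result $\zeta$ is supported in $\Omega$ and equals one on the $\delta/4$-neighborhood. Put $F=\zeta e^{-Z_f}$. Its derivatives of order at most 9 are $O(n^{10k})$ everywhere. As $D=100k$, the irregular forms contribute $O(n^{-50k})$ to each expectation below, and we omit these terms.

\vs
{\bf Lemma 4.2.} {\it For any two admissible arrays $\xi$ and $\xi'$, we have $|\E F(\xi)-\E F(\xi')|\le C/\log n$.}

\vs
{\it Proof.} In this proof the derivatives are taken with respect to $\xi$. The coefficient $J_e$ is a multiple of $\xi_e$ by a factor $O(n^{-(k-1)/2})$. Changing at most three entries within $[-B,B]$ changes $h$ by $o(1)$ in norm. So if the initial form is regular, then $\zeta=1$ throughout the change. By (4.4), $|\partial^\alpha F|\le C\tau^{|\alpha|}$ there, where $\tau=n^{-(k-1)/2+1/100}$.

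Let $\xi^t$ be the admissible array in which each entry independently equals $\xi'_e$ with probability $t$ and $\xi_e$ otherwise. The derivative of $\E F(\xi^t)$ is the sum over $e$ of the differences obtained by giving the entry $e$ the two laws. Expand each difference at $\xi_e=0$. The terms of order at most two cancel.

When one entry moves within $[-B,B]$, Lemma 4.1 shows that each $V_a$ and $\s^a$ moves by $o(1)$. Hence $\CS_e$ changes by at most a bounded factor and an additive term $e^{-n/2}$. The additive term accounts for the wells near the level $n(E_0-\delta)$, where $f=0$. We may therefore evaluate all the $\CS_e$ at the same array $\xi^t$. Using $\E|\xi_e|^3\le B$, $\E\xi_e^4\le B^2$ and (4.4), we get
$$
\Big|\frac d{dt}\E F(\xi^t)\Big|\le CB\sum_e\big|\E\partial_e^3F|_{\xi_e=0}\big|+CB^2n^{-2(k-1)}n^k. \eqno(4.5)
$$
The last term is at most $Cn^{3-k}/\log n$.

To bound the first term, note that $F$ is invariant under the change of sign of all entries that contain a given vertex $i$. Suppose that $i$ is covered an odd number of times by the multi-index $\alpha$. Then $\partial^\alpha F$ changes sign. Hence $2\E\partial^\alpha F$ is the difference of the expectations for the array and for its reflection. These two arrays have the same first two moments and differ in at most $n^{k-1}$ entries, which we exchange one at a time. We note that
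$$
n^{k-1}B\tau^3\le n^{-0.47},\qquad n^{k-1}B^2\tau^4\le n^{-0.96}.
$$

First take $\partial^\alpha=\partial_e^3\partial_{e'}^3$ with $e\ne e'$ and $\xi_e=\xi_{e'}=0$, and choose $i\in e\setminus e'$. Taylor's formula with a third order remainder gives
$$
\big|\E\partial_e^3\partial_{e'}^3F|_{\xi_e=\xi_{e'}=0}\big|\le C\tau^6n^{-0.47},
$$
for all admissible laws of the other entries. Next take $\partial^\alpha=\partial_e^3$ with $\xi_e=0$, and choose $i\in e$. Expand with a fourth order remainder. The third order terms are those just estimated, so
$$
\big|\E\partial_e^3F|_{\xi_e=0}\big|\le C\tau^3(n^{-0.94}+n^{-0.96}).
$$
The first term of (4.5) is therefore $O(n^{1-0.47-0.94})=O(n^{-0.41})$. $\Box$

\vs
It remains to compute $\E F$ for one array. The next lemma is proved in Section 5.3.

\vs
{\bf Lemma 4.3.} {\it Let $\{\eta_j\}$ be the Poisson process of intensity $e^{-c_0t}dt$, shifted by $+\ell\chi$. Let $f=f_0+\vep f_\beta$, where $\beta>c_0$ and $\vep>0$. For $h=(1+3\ell/n)^{1/2}h^o$,
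$$
\E F\to\E\exp\Big\{-\sum_j\big(f_0(\eta_j)+\vep e^{\beta\eta_j}\big)\Big\}.
$$}

By Lemma 4.2, the same limit holds for every admissible array. The sum on the right is almost surely finite. Letting $\vep\to0$, first with $f_0=0$ and then with general $f_0$, we conclude that
$$
Z_{f_{\beta_0}}\hbox{ is tight},\qquad\{V_a-m_n\}\to\{\eta_j\}\hbox{ in law}. \eqno(4.6)
$$

\subsection{Removal of the penalty}

{\bf Lemma 4.4.} {\it With probability tending to one, every critical point $\s$ of $H$ with $H(\s)\ge m_n-\log n$ satisfies $|\s_S|^2\le A_1\CL(|S|)$ for all $S$.}

\vs
{\it Proof.} Here the constants $C$ depend only on $k$. We use the variable $x$ and write $\tilde h=\tilde H/n$ and $w=W/n$. We work on the event where the conclusions of Theorem 3.1 hold for $\vep_1$ and $\vep_2$, and where $Z_{f_{\beta_0}}\le n/2$. By (4.6), its probability tends to one.

For a set $S$, let $\CY_S$ be the set of critical points $y$ of the restriction of $\tilde h$ to the subsphere $\{y\in\bS:y_S=0\}$ such that $n\tilde h(y)\ge m_n-\delta n/4$. The subsphere is totally geodesic. So by (4.2) a well contains at most one such point, and its value does not exceed $V_a$. On our event, therefore, for every $S$,
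$$
\sum_{y\in\CY_S}e^{\beta_0(n\tilde h(y)-m_n)}\le n. \eqno(4.7)
$$
The set $\CY_S$ and the event (4.7) depend only on the entries disjoint from $S$.

\vs
{\it A large cavity field.} Suppose that a critical point $x$ violates the assertion. Let $S$ maximize $|\s_S|^2-A_1\CL(|S|)$, and put $u=x_S$. Then $n|u|^2>A_1\CL(|S|)$. Since $A_1\ge64$, (3.1) gives $|u|\le2\vep_2$. In particular $|S|\le\delta_1n$.

By maximality and the subadditivity of $\CL$, we have $|\s_{S'}|^2\le A_1\CL(|S'|)$ for every $S'$ disjoint from $S$. So the $j$-th largest of the numbers $\s_i^2$, $i\notin S$, is at most $A_1\log(en/j)$. By (4.1),
$$
w(\lambda x_{S^c})=0\quad\hbox{for }\lambda^2\le2. \eqno(4.8)
$$

The point $y^0=x_{S^c}/|x_{S^c}|$ is within $2|u|$ of the critical point $x$. Hence $\tilde h(y^0)=h(y^0)\ge h(x)-C|u|^2$, and $y^0$ lies in a well. Let $y$ maximize $\tilde h$ on the intersection of this well with the subsphere. Then $y\in\CY_S$, and $x$ and $y$ lie in the same well of $H$. Consequently,
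$$
h(x)-C|u|^2\le\tilde h(y)\le h(y)\le h(x)-\frac\gamma4|x-y|^2,
$$
so that $|x-y|\le C|u|$. Let $g=(\partial_ih(y))_{i\in S}$. Since $\nabla h(x)=kh(x)x$, we have $|g|\le C|u|$.

Write $x=(y+v)/|y+v|$ with $v\perp y$. Then $|v|\le C|u|$, $v_S=|y+v|\,u$, and
$$
h(x)=h(y)+\la g,v_S\ra+\la\nabla h(y),v_{S^c}\ra-\tfrac12Q_y(v)+O(|u|^3).
$$
The vector $v_{S^c}$ is tangent to the subsphere at $y$. By the criticality of $y$, the convexity of $w$ and (4.8),
$$
\la\nabla h(y),v_{S^c}\ra=\la\nabla w(y),v_{S^c}\ra\le w(y+v_{S^c})-w(y)=-w(y).
$$
By (3.2), $Q_y(v)\ge|u|^2/\chi-\vep_1|v|^2$. Therefore
$$
\la g,u\ra\ge h(x)-\tilde h(y)+\Big(\frac1{2\chi}-C\vep_1\Big)|u|^2. \eqno(4.9)
$$

Round $u$ away from zero to get $\bar u\in n^{-1/2}{\mathbb Z}^S$. Then $|\bar u-u|\le\sqrt{|S|/n}\le\vep_1|u|$. Obtain $\bar y$ from $y$ by setting to zero the coordinates of modulus greater than $(n|\bar u|)^{-1/2}$. Since $P\le A+1$ at $y$,
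$$
|y-\bar y|^2\le(A+1)|\bar u|^{(D-2)/2}\le\vep_1^2|\bar u|^2 .
$$
So (4.9) implies that $Y=\la\nabla h(\bar y),\bar u\ra$ satisfies
$$
nY\ge m_n-\log n-n\tilde h(y)+\Big(\frac1{2\chi}-C\vep_1\Big)n|\bar u|^2. \eqno(4.10)
$$

{\it The probability of such a field.} Fix $S$ and $\bar u$, condition on the entries disjoint from $S$, and fix $y\in\CY_S$. Then $Y$ is a sum of independent centered terms, indexed by the sets $e$ with $|e\cap S|=1$. Its variance is at most $(1+o(1))k|\bar u|^2/n$. Each term has at least two factors from $\bar y$, so it is bounded by $2\omega/n$.

Apply (2.3) with $t=n\beta_0$, and put $c_2=\beta_0(1/\chi-k\beta_0)/8>0$. If $\vep_1$ is small, the conditional probability of (4.10) is at most
$$
n^{\beta_0}\,e^{\beta_0(n\tilde h(y)-m_n)}\,e^{-2c_2n|\bar u|^2}.
$$
On the event (4.7), we sum this over $y\in\CY_S$. We then sum over the lattice points $\bar u$ with $n|\bar u|^2\ge A_1\CL(|S|)$, and over $S\ne\emptyset$. The result is at most
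$$
n^{\beta_0+1}\sum_{s=1}^nC^s\,e^{(1-c_2A_1)\CL(s)} .
$$
Since $\CL(s)\ge\max\{s,\log n\}$, this tends to zero if $A_1$ is large. $\Box$

\subsection{Proof of Theorem 1.1}

Let $\s$ be a critical point of $H$ with $H(\s)\ge m_n-\log n$. Lemma 4.4 with $|S|=1$ gives (c). By Lemma 4.4 and (4.1), we also have $P(\s)\le A-1$. So $W$ vanishes near $\s$, and $\s$ is one of the points $\s^a$.

Conversely, let $V_a\ge m_n-\log n$. Then $\s^a$ lies in a well of $H$. The critical point of that well has value at least $V_a$, so it is some $\s^{a'}$. It is within distance $r\sqrt n/2$ of $\s^a$, so $a'=a$.

Thus, with probability tending to one, the critical values of $H$ above $m_n-\log n$ are exactly the numbers $V_a$ above this level. By (4.6), after the shift by $-m_n$ they converge to $\{\eta_j\}$. The tightness of $Z_{f_{\beta_0}}$ prevents points from escaping to $+\infty$, so the maxima converge as well.

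Finally, removing the factor $(1+3\ell/n)^{1/2}$ lowers these values by $3\ell E_0/2+o(1)$. The total shift is $\ell\chi-3\ell E_0/2=-\kappa$. This proves (a) and (b). $\Box$

\section{Auxiliary statements}

\subsection{Proofs of Lemmas 2.1 and 2.2}

At a fixed point $x\in\bS$, the value of $h^G$, its tangential gradient and the restriction $M$ of $\nabla^2h^G(x)$ to $x^\perp$ are independent. The matrix $M$ is a GOE matrix with limiting spectral law $\mu$ \cite{ABC}. Let ${\cal B}$ be a set of pairs $(x,M)$. By the Kac--Rice formula, the expected number of critical points with $(x,M)\in{\cal B}$ and value in an interval $I$ equals
$$
e^{n(1-\log k)/2+o(n)}\int_Ie^{-ns^2/2}\,\E\big[|\det(ks-M)|;\,(x,M)\in{\cal B}\big]\,ds, \eqno(5.1)
$$
where $x$ is now uniform on $\bS$. The prefactor does not depend on $I$ or ${\cal B}$.

Let $|s-E_0|\le\gamma/k$. Gaussian concentration for $\Tr\log\max\{|ks-M|,\gamma\}$ gives
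$$
\E\det(ks-M)^2\le\exp\Big\{2n\int\log|ks-t|\,\mu(dt)+o(n)\Big\}.
$$
Suppose that $\P({\cal B})\le e^{-an}$ and $I=[E_0-\delta',E_0+\delta']$. By the Cauchy--Schwarz inequality, (5.1) is at most $\exp\{n(\Theta(E_0-\delta')-a/2+o(1))\}$. This is exponentially small if $\delta'$ is small.

Fix a small $\eta$, and let $u'$ be the projection of $u$ on $x^\perp$. We take for ${\cal B}$ the set where one of the following inequalities fails:
$$
\|M\|\le kE_0-2\gamma+\eta,\qquad\pi(x)\le\vep/2,\qquad|\la u,x\ra|\le\eta,\qquad|M[u',u']|\le\eta,
$$
$$
|\la u',(kE_0-M)^{-1}u'\ra-\chi|\le\eta,\qquad|n^{-1}\Tr(kE_0-M)^{-1}-\chi|\le\eta .
$$
Concentration on the sphere and for the GOE gives $\P({\cal B})\le e^{-an}$, where $a=a(\eta,\vep)>0$. So, outside an exponentially small event, all critical points with values in $I$ satisfy these inequalities. For $v\perp x$ we have $\la u,v\ra^2\le Q_x(v)\la u',Q_x^{-1}u'\ra$. Hence these critical points satisfy the assertions of Lemma 2.1 with $\vep/2$, if $\eta$ and $\delta'$ are small.

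Now let $\delta\le\delta'$, and assume that $\|h^G\|\le E_0+\delta$. Let $h^G(x)\ge E_0-\delta$, and let $x^*$ maximize $h^G$ on the connected component of $\{h^G\ge E_0-\delta\}$ that contains $x$. Then $x^*$ is a critical point with $Q_{x^*}\ge3\gamma/2$. The third derivatives are bounded, so $h^G(y)\le h^G(x^*)-\gamma|y-x^*|^2/2$ on a ball of fixed radius around $x^*$. For small $\delta$, the component therefore lies within $2\sqrt{\delta/\gamma}$ of $x^*$. Lemma 2.1 follows by continuity, after decreasing $\delta$.

\vs
For Lemma 2.2, the density of the values of the local maxima is proportional to
$$
e^{-ns^2/2}\,\E[\det(ks-M);\,M<ks].
$$
By Pr\'ekopa's theorem this is log-concave in $s$. Let $N_j$ be the expected number of local maxima of $H^G$ with values in $[m_n-j-1,m_n-j]$. The sequence $N_j$ is then log-concave, so $N_j\le N_0(N_1/N_0)^j$. By (G1) and Fatou's lemma, $N_0$ has a finite positive limit and $N_1/N_0\to e^{c_0}$. Hence $\sum_{j\ge0}e^{-\beta j}N_j$ is bounded. The contribution of the values above $m_n$ is tight by (G1). $\Box$

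\subsection{Proof of Lemma 4.1}

Write $\s=\s^a$, and introduce the Euclidean norm $\|y\|_*^2=|y|^2+\nabla^2W(\s)[y,y]$. We first show that the derivatives of $W$ at $\s$ of orders $2\le j\le11$ are bounded in this norm. By polarization, it suffices to prove that
$$
|\nabla^jW(\s)[y,\dots,y]|\le C\big(1+\nabla^2W(\s)[y,y]\big)\quad\hbox{for }|y|\le1. \eqno(5.2)
$$
Let $P_j$ be the $j$-th derivative of $P$ in the direction $y$, and let $t=(P(\s)-A)_+\le1$. By H\"older's inequality, $|P_j|\le Cn^{-j/D}$. For $j\ge2$ we also have $|P_j|\le C(P_2+1/n)$. Moreover,
$$
\nabla^2W[y,y]=nD(D-1)t^{D-2}P_1^2+nDt^{D-1}P_2 .
$$
The left side of (5.2) is bounded by a sum of terms $Cnt^{D-p}|P_{j_1}\cdots P_{j_p}|$ with $j_1+\dots+j_p=j$. If $t\le n^{-1/D}$, each term is $O(1)$. Otherwise $|P_i|\le Ct$ for all $i$. In that case a term with some $j_i\ge2$ is at most $Cnt^{D-1}(P_2+1/n)$, and the remaining term is at most $Cnt^{D-2}P_1^2$. This proves (5.2).

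Use the chart $\Pi(y)=(\s+y)(1+|y|^2/n)^{-1/2}$, $y\perp\s$, and put
$$
\Phi(y,\tau)=\tilde H(\Pi(y))+\sum_{l=1}^j\tau_l\,\frac{\Pi(y)_{\iota_l}}{s_{\iota_l}(\s)} .
$$
For $|y|\le1$, the derivatives of $\Pi$ at zero in the direction $y$ are bounded multiples of $y$ and of $\s/n$. We have $\|\s/n\|_*\le C$, and $\nabla\tilde H(\s)$ is a bounded multiple of $\s$. The derivatives of $H$ of order at least two are bounded, and so are all derivatives of the normalized monomials at $\s$.

Together with (5.2), this shows that all derivatives of $\Phi$ at the origin, of orders from 1 to 11, are bounded when $y$ is measured in $\|\cdot\|_*$. By (4.2), $-\nabla_y^2\Phi(0,0)[y,y]\ge c\|y\|_*^2$. The implicit function theorem gives a solution $y(\tau)$ of $\nabla_y\Phi=0$. Differentiating this equation repeatedly, we see by induction that the derivatives of $y(\tau)$ at zero are bounded in $\|\cdot\|_*$. Hence the derivatives of $\Phi(y(\tau),\tau)$ are bounded too. Since $\tau_l/s_{\iota_l}$ is the increment of $J_{\iota_l}$, the lemma follows. $\Box$

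\subsection{Proof of Lemma 4.3}

We restore the monomials with repeated indices by a Gaussian interpolation. The idea of following the critical values under a small independent perturbation comes from \cite{SZ}. Put
$$
h_t=\lambda_th^o+\sqrt t\,h^d,\qquad\lambda_t^2=1+3\ell(1-t)/n,\qquad0\le t\le1 .
$$
Then $h_0$ is the form of the lemma, and $h_1=h^G$.

\vs
{\it Covariances and regularity.} Let $R_j=n^{-1}\sum_i(\s_i\s_i')^j$ and $R=R_1$. By inclusion--exclusion, the covariance of $H^d$ is
$$
\CC^d(\s,\s')=\ell R_2R^{k-2}+\dots,
$$
where the dots stand for a fixed linear combination of the products $n^{1-k+p}R_{j_1}\cdots R_{j_p}$ with $p\le k-2$ and $j_1+\dots+j_p=k$. On the set $\{P\le A+1\}$ we have $\CC^d=O(1)$. A net of mesh $1/n$ and the bound $\|h^d\|\le C$ show that $|h^d|\le n^{-1/3}$ on this set, with high probability.

Up to $O(1/n)$ in norm, $h_t$ is the convex combination $(1-\sqrt t)h^o+\sqrt t\,h^G$. The three forms differ by $o(1)$ on $\{P\le A+1\}$. So Theorem 3.1 and Lemma 2.1 imply that $h_t$ is regular with high probability.

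On $\{P\le A+1\}$, the derivative in $t$ of the covariance of $H_t$ is
$$
\dot\CC(\s,\s')=\ell R^{k-2}(R_2-3R^2)+O(1/n).
$$
Let $G_a$ be the inverse of $-{\rm Hess}\,\tilde H_t$ at $\s^a$, extended by $G_a\s^a=0$. By (4.2), $\|G_a\|\le2/\gamma$. The first and second derivatives of $V_a$ in the direction of a form $Y$ are $Y(\s^a)$ and $\la\nabla Y,G_a\nabla Y\ra$. Put $\dot\CC_{aa'}=\dot\CC(\s^a,\s^{a'})$ and
$$
T_a=\sum_{i,l}(G_a)_{il}\,\partial_i\partial_l'\dot\CC(\s^a,\s^a).
$$
Direct differentiation gives
$$
T_a=\ell\Big[\frac4n\sum_i(\s_i^a)^2(G_a)_{ii}+\big((k-2)R_2(\s^a,\s^a)-3k\big)\frac{\Tr G_a}n\Big]+O(1/n). \eqno(5.3)
$$
All the numbers $\dot\CC_{aa'}$ and $T_a$ are bounded.

For a fixed weight, write $f'_a=f'(V_a-m_n)$ and $f''_a=f''(V_a-m_n)$. Gaussian integration by parts gives
$$
\frac d{dt}\E F(h_t)=\frac12\E F\Big[\sum_{a,a'}f'_af'_{a'}\dot\CC_{aa'}-\sum_af''_a\dot\CC_{aa}-\sum_af'_aT_a\Big]+o(1). \eqno(5.4)
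$$

{\it The endpoint $t=1$.} Distinct wells of $\tilde H^G$ lie in distinct wells of $H^G$, whose maxima are at least as high. So $Z_{f_\beta}$ is tight for every $\beta>c_0$, by Lemma 2.2.

By rotation invariance, each of the highest critical points of $H^G$ is uniformly distributed on the sphere. Hence it has $P<A$ with probability tending to one. As in Section 4.4, for fixed $L$ the numbers $V_a\ge m_n-L$ are then exactly the critical values of $H^G$ above $m_n-L$. For $c_0<\beta'<\beta$, the wells with $V_a<m_n-L$ contribute at most
$$
e^{-(\beta-\beta')L}Z_{f_{\beta'}} \eqno(5.5)
$$
to $Z_{f_\beta}$. Therefore (G1) shows that $\E F(h_1)$, computed with the weight $f(\cdot+\ell\chi)$, has the limit stated in the lemma.

\vs
{\it Tightness for all $t$.} Take the weight $\vep f_{\beta'}$ with $\vep\le1$ and $\beta'>c_0$. The right side of (5.4) is bounded in absolute value by
$$
C\,\E F\,(Z_f+Z_f^2)+o(1)\le C(1-\E F)+o(1),
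$$
where $C$ does not depend on $\vep$. Gronwall's inequality gives $1-\E F(h_t)\le C(1-\E F(h_1))+o(1)$. Hence $Z_{f_{\beta'}}$ is tight for every $t$. In particular, for fixed $L$ the number of wells with $V_a\ge m_n-L$ is tight.

\vs
{\it The highest wells.} Fix $t$ and $L$. We claim that, for the wells with values at least $m_n-L$,
$$
\dot\CC_{aa'}\to0,\qquad T_a\to-2\ell\chi \eqno(5.6)
$$
in probability. We write $O_P(1)$ for a tight quantity.

Let $H'$ be an independent copy of $(\lambda_t^2-t)^{1/2}H^d$. Then $\bar H=H_t+H'$ has the law of $\lambda_tH^G$. Conditionally on $H_t$, the second moments of $H'(\s^a)$ and of the Hilbert--Schmidt norm of $\nabla^2H'(\s^a)$ are bounded. For the second of these, note that $\partial_i\partial_l\partial_i'\partial_l'\CC^d$ carries a factor $n^{-2}$ when $i\ne l$ and a factor $n^{-1}$ when $i=l$, and use $P(\s^a)\le A+1$.

It follows that $\bar H(\s^a)\ge m_n-O_P(1)$, whereas $\max\bar H\le m_n+O_P(1)$. By strong concavity in the wells of $\bar H$, the point $\s^a$ is at distance $O_P(1)$ from a critical point $\bar\s^a$ of $\bar H$ with value $m_n+O_P(1)$. Distinct wells give distinct points $\bar\s^a$. By (G1), $R(\s^a,\s^{a'})\to0$ for $a\ne a'$. As $k\ge3$, this gives $\dot\CC_{aa'}\to0$.

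The point $\bar\s^a$ is among a tight number of highest critical points of $\bar H$. Let $\bar G_a$ be the inverse of minus the Hessian there. For the $j$-th highest point, the pair $(\bar\s,\bar G)$ has a rotation invariant law. So $\bar\s$ is uniform, and given $\bar\s$ the law of $\bar G$ is invariant under the rotations of $\bar\s^\perp$. Together with Lemma 2.1, this shows that $P(\bar\s^a)<A-1$ with probability tending to one, and that
$$
\frac1n\sum_i(\bar\s^a_i)^4\to3,\qquad\frac1n\Tr\bar G_a\to\chi,\qquad\frac1n\sum_i(\bar\s_i^a)^2(\bar G_a)_{ii}\to\chi .
$$
Since $|\s^a-\bar\s^a|=O_P(1)$, the penalty vanishes near $\s^a$. Moving from $\s^a$ to $\bar\s^a$ changes the Hessian of $\bar H$ by $O_P(n^{-1/2})$ in operator norm. Together with the bound on $\nabla^2H'$, this shows that $G_a-\bar G_a$ has Hilbert--Schmidt norm $O_P(1)$.

The three limits therefore hold for $(\s^a,G_a)$ as well. They give $\dot\CC_{aa}\to0$ and, by (5.3), $T_a\to\ell(4+3(k-2)-3k)\chi=-2\ell\chi$. This proves (5.6).

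\vs
{\it Conclusion.} Use the weight $f(\cdot+t\ell\chi)$ at time $t$. Its dependence on $t$ adds the term $-\ell\chi\,\E F\sum_af'_a$ to (5.4). By (5.5), (5.6) and bounded convergence, the total derivative tends to zero for each $t$. It is also uniformly bounded. So the expectations at $t=0$ and at $t=1$ have the same limit. $\Box$

\subsection{Proof of Proposition 1.3}

Choose $\lfloor n/(2k)\rfloor$ disjoint sets of $k-1$ vertices in the first half of the vertex set. For each of them, count the vertices of the second half that complete it to an edge. These counts are independent binomial variables. For fixed $\alpha>1$, each is at least $\alpha np$ with probability at least $e^{-C(\alpha)np}$.

If $C(\alpha)b'\le1/2$, then with probability tending to one some count is at least $\alpha np$. The corresponding fiber of ${\cal A}-\E{\cal A}$ has Euclidean norm at least $(1-p)\sqrt{\alpha np}$. By Banach's theorem, $\|h\|\ge\sqrt{\alpha(1-p)/k!}$. It remains to take $\alpha=2\,k!\,(E_0+1)^2$. $\Box$

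\end{document}
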